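\documentclass[12pt]{amsart}

\usepackage{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\renewcommand{\phi}{\varphi}

\newcommand{\disc}{\operatorname{Disc}}
\newcommand{\nm}{\operatorname{Nm}}
\newcommand{\tr}{\operatorname{Tr}}

\newcommand{\af}{\mathbb{A}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\ida}{\mathfrak{a}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Number Fields with Alternating Galois Group]{Sharper Upper Bounds for the Number of Number Fields with Alternating Galois Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N(n,A_n,X)$ count the number fields of degree $n$ with Galois group $A_n$ and discriminant at most $X$. Larson and Rolen bounded it by a power of $X$ with exponent close to $\frac{n+1}{4}$. Later work lowered the exponent to $\frac n4$, and to $O((\log n)^2)$ for large $n$. We obtain the exponent $\big(\frac{1}{\sqrt2}+o(1)\big)\log_2 n$, even when all fields of degree $n$ are counted. For $A_n$ we also give explicit exponents, which are below $\frac n4$ for every $n\geq 6$; for instance, the exponent in degree $20$ drops from $5$ to $3.19$. The proofs use a determinant method that treats a whole flag of subvarieties at once, and auxiliary polynomials whose values are divisible by a high power of the field discriminant.
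\end{abstract}
\maketitle

\section{Introduction and Statement of Results}

Given a transitive group $G\subseteq S_n$, write $N(n,G,X)$ for the number of isomorphism classes of degree $n$ number fields $K$ with Galois group $G$ and $|D_K|\leq X$. Write $N(n,X)$ for the same count with no condition on the group. One expects $N(n,X)$ to grow linearly in $X$. The classical upper bound is Schmidt's \cite{Schmidt},
\[N(n,X)\ll X^{\frac{n+2}{4}},\]
and its exponent was lowered by an amount of order $1/n$ in \cite{AGH} and \cite{BSW}. For large $n$, Ellenberg and Venkatesh \cite{EV}, Couveignes \cite{Couveignes}, and Lemke Oliver and Thorne \cite{LOT} made much larger gains, arriving at
\[N(n,X)\ll X^{c(\log n)^2}.\]
Lemke Oliver \cite{LO} showed that $c=1.487$ is admissible, and improved on \cite{BSW} for all $n\geq 23$.

Our main concern is the group $A_n$, for which Malle \cite{Malle} predicts $N(n,A_n,X)=X^{\frac12+o(1)}$. Larson and Rolen \cite{LR} proved
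\[N(n,A_n,X)\ll X^{\frac{n^2-2}{4(n-1)}}(\log X)^{2n+1},\]
and Bhargava \cite[Theorem 20]{Bhargava} replaced the right side by $X^{\frac n4+\epsilon}$. For large $n$, the best bound in the literature is the one for $N(n,X)$. We prove the following two results.

\begin{thm}\label{mainthm}
There is an absolute constant $C$ such that, for every $n\geq 6$,
\[N(n,A_n,X)\leq N(n,X)\ll X^{\frac{1}{\sqrt2}\log_2 n+C\sqrt{\log n\log\log n}}.\]
\end{thm}

\begin{thm}\label{explicit}
Let $n\geq 6$. Then $N(n,A_n,X)\ll X^{\theta+\epsilon}$ in each of the following cases.
\begin{enumerate}
\item[(a)] $n\geq 9$, $q$ is the largest integer with $q(q+1)\leq n+3$, and
\[\theta=\frac{1}{2(n-1)}\left(\frac{n(n+1)}{2q}+nq-\frac{q^3-4q+21}{6}\right)=\frac23\sqrt n+O(n^{-1/2}).\]
\item[(b)] $r$ is a positive integer with $2^r\leq n$, and
\[\theta=\frac{(n-1)r}{n+1-2^r}+\frac{n-2^r}{2^{r+1}}.\]
For $n\geq 8$, a suitable $r$ gives $\theta<\frac43\log_2 n$.
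\item[(c)] $n\leq 9$ and $\theta=\frac n4-\frac{1}{4(n-1)}$.
\end{enumerate}
\end{thm}

\begin{rem}
Constants implied by $\ll$ may depend on $n$ and on $\epsilon>0$. We put $\nn=\{0,1,2,\ldots\}$.
\end{rem}

The table compares the exponents, rounded up, in some degrees where Bhargava's was the smallest in the literature. For $n=30$, $50$ and $100$, part (a) gives $3.83$, $4.87$ and $6.78$.
\[
\begin{array}{l|ccccccc}
n & 7 & 8 & 9 & 10 & 12 & 16 & 20\\ \hline
\text{Larson--Rolen} & 1.96 & 2.22 & 2.47 & 2.73 & 3.23 & 4.24 & 5.24\\
\text{Bhargava} & 1.75 & 2 & 2.25 & 2.5 & 3 & 4 & 5\\
\text{Theorem~\ref{explicit}} & 1.71 & 1.97 & 2.22 & 2.36 & 2.55 & 2.92 & 3.19
\end{array}
\]
Our exponents still tend to infinity with $n$. Thus we prove neither Malle's prediction nor the weaker conjecture, discussed in \cite{LO}, that one exponent works in all degrees.

As in \cite{EV,Couveignes,LOT}, we represent a field by the conjugates of $r$ small algebraic integers, which form an integral point of $(\af^r)^n/G$. We count these points by the determinant method of Bombieri and Pila \cite{BP}, in the $p$-adic form of Heath-Brown \cite{HB}, using many auxiliary primes as Salberger does \cite{Salberger}.

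There are two new ingredients. The first is Proposition~\ref{count}. As the modulus grows, a residue class is confined to smaller and smaller subvarieties, and the proposition bounds the moduli at all of these steps by a single inequality. The second is the use of the ramified primes, at which two conjugates collide. Polynomials vanishing to high order on the diagonals of $(\af^r)^n$ therefore take values divisible by a high power of $D_K$. We construct enough of them with the linear algebra version of the Lov\'asz local lemma, due to Ambainis, Kempe and Sattath \cite{AKS}. This is the source of the factor $\frac1{\sqrt2}$.

\section{Point Counting via Nested Congruences}\label{sec:count}

We begin with two lemmas of linear algebra, which will tell us at which points to evaluate a determinant. Let $E\supseteq F_1\supseteq\cdots\supseteq F_w$ be fields of characteristic zero. Let $\partial_1,\ldots,\partial_w$ be commuting derivations of $E$ such that $\partial_i$ kills $F_i$. For $a\in\nn^i$ put $\partial^a=\partial_1^{a_1}\cdots\partial_i^{a_i}$ and $|a|=a_1+\cdots+a_i$. Fix a vector $v\in E^R$ whose derivatives $\partial^av$, for $a\in\nn^w$, span $E^R$.

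For $0\leq i\leq w$, write the elements of $\nn^w$ as $(a,b)$, with $a\in\nn^i$ and $b=(b_{i+1},\ldots,b_w)$. The \emph{$i$-slices} of a finite set $\Gamma\subset\nn^w$ are the sets $\Gamma_b=\{a:(a,b)\in\Gamma\}$, and we put
\[\mu_i(\Gamma)=\sum_{(a,b)\in\Gamma}|a|.\]

\begin{defi}
An \emph{$i$-family} is a collection of embeddings $\phi_b$ of $E$ into one field $U$, indexed by $b=(b_{i+1},\ldots,b_w)$, with the following property: for $i<l\leq w$, the restriction of $\phi_b$ to $F_l$ depends only on $b_{l+1},\ldots,b_w$. A set $\Gamma\subset\nn^w$ of size $R$ is \emph{$i$-free} if, for some $i$-family, the vectors $\phi_b(\partial^av)$ with $(a,b)\in\Gamma$ are linearly independent over $U$.
\end{defi}

\begin{lm}\label{staircase}
There is a $0$-free set $\Gamma$ with the following property. If $1\leq i\leq w$, and $\Gamma'$ is an $i$-free set whose $i$-slices satisfy $\#\Gamma'_b=\#\Gamma_b$ for all $b$, then $\mu_i(\Gamma')\geq\mu_i(\Gamma)$.
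\end{lm}

\begin{proof}
By hypothesis there is a $w$-free set. We modify it for $i=w,w-1,\ldots,1$ in turn. At step $i$ we are given an $i$-free set. Among the $i$-free sets with the same sizes of $i$-slices, choose $\Gamma$ so that $\sum_{(a,b)\in\Gamma}a\in\nn^i$ is least in the graded lexicographic order. In particular, $\mu_i(\Gamma)$ is least. Later steps preserve the sizes of the $i$-slices and do not increase $\mu_i$. So we need only show that this $\Gamma$ is $(i-1)$-free.

Let $(\phi_b)$ witness that $\Gamma$ is $i$-free, and let $\mathbf e=(0,\ldots,0,1)\in\nn^i$. We claim that
\begin{equation}\label{closed}
a\notin\Gamma_b\quad\Longrightarrow\quad a+\mathbf e\notin\Gamma_b.
\end{equation}
Fix $b$, and replace the single embedding $\phi_b$ by
\[\psi=\phi_b\exp(t\partial_i)\colon E\to U((t)),\qquad \psi(u)=\sum_{j\geq0}\phi_b(\partial_i^ju)\frac{t^j}{j!}.\]
This gives another $i$-family, because $\partial_i$ kills $F_l$ for $l\geq i$. Let $v_a$ be the class of $\psi(\partial^av)$ modulo the span of the vectors belonging to the other slices. That span is defined over $U$, so $d/dt$ acts on the quotient, and it sends $v_a$ to $v_{a+\mathbf e}$. Setting $t=0$ shows that the $v_a$ with $a\in\Gamma_b$ form a basis of the quotient. The expansion of any $v_a$ in this basis involves no index larger than $a$, since otherwise an exchange would contradict the choice of $\Gamma$. If $a\notin\Gamma_b$, then differentiating the expansion of $v_a$ shows that $v_{a+\mathbf e}$ is a combination of basis vectors with indices smaller than $a+\mathbf e$. This proves \eqref{closed}.

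Now put $\phi_{(j,b)}=\phi_b\exp(jt\partial_i)$ for $j\in\nn$. These embeddings form an $(i-1)$-family. Fix $a'\in\nn^{i-1}$ and $b$. By \eqref{closed}, the $j$ with $(a',j,b)\in\Gamma$ form an initial segment of $\nn$. Without changing the span of the corresponding vectors $\phi_{(j,b)}(\partial^{a'}v)$, we may therefore replace them by the divided differences
\[t^{-j}\phi_b\big(\exp(t\partial_i)-1\big)^j\partial^{a'}v.\]
At $t=0$ these become $\phi_b(\partial_i^j\partial^{a'}v)$, which are independent as $(a',j,b)$ runs over $\Gamma$. Hence $\Gamma$ is $(i-1)$-free.
\end{proof}

\begin{lm}\label{realize}
Suppose that each $F_l$ is the fixed field of a group $G_l$ acting on $E$, where $G_1\subseteq\cdots\subseteq G_w$. If $\Gamma$ is $0$-free, then this is witnessed by a $0$-family of elements of $G_w$.
\end{lm}

\begin{proof}
For finite $A\subset\nn^l$ we define a subspace $S_l(A)$ of $\bigwedge^{\#A}E^R$. When $l=0$, it is $E$ if $A$ is empty and $Ev$ otherwise. When $l\geq1$, put $A_j=\{a:(a,j)\in A\}$ and
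\[S_l(A)=\bigwedge_j\operatorname{span}_E\big(G_l\cdot S_{l-1}(A_j)\big).\]
Each factor is stable under $G_l$, so its reduced echelon basis has coordinates in $F_l$. The $U$-span of its image under an embedding $E\to U$ therefore depends only on the restriction of the embedding to $F_l$.

Let $(\phi_a)$ witness that $\Gamma$ is $0$-free. By the last observation and induction on $l$, the wedge product $\bigwedge_{a\in\Gamma_b}\phi_{(a,b)}(v)$ lies in the $U$-span of $\phi_{(0,b)}(S_l(\Gamma_b))$, for every $l$-slice $\Gamma_b$. Hence $S_w(\Gamma)\neq0$. But $S_w(\Gamma)$ is spanned by the products $\bigwedge_{a\in\Gamma}\sigma_a(v)$ in which
\[\sigma_a=g_{(a_w)}\,g_{(a_{w-1},a_w)}\cdots g_{(a_1,\ldots,a_w)},\qquad g_{(a_l,\ldots,a_w)}\in G_l.\]
Every such collection $(\sigma_a)$ is a $0$-family.
\end{proof}

To apply derivations to integral points, we pass to a nonstandard model. Let $\Omega$ be an $\aleph_1$-saturated and strongly $\aleph_1$-homogeneous elementary extension of $(\qq,\zz,+,\cdot,<)$. Fix an infinite positive integer $X\in\Omega$, and add it to the language as a constant. The word \emph{definable} allows no further parameters unless we name them. Integers and primes are those of $\Omega$, but $\zz$, $\qq$ and $\nn$ keep their usual meanings, and all degrees and dimensions are standard. We use the notation
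\[\log_X|u|=\inf\{c\in\qq:|u|\leq X^c\}.\]

From now on, $E$ is the field of fractions of the ring of integers $u\in\Omega$ with $\log_X|u|<\infty$. Its definable elements form a countable subfield $F_\emptyset$. The \emph{locus} of a point over a field $F$ is the smallest $F$-variety containing it.

\begin{defi}
For a vector of integers $y\in E^s$, let $\delta(y)$ be the infimum of $\log_X\#A$ over the definable sets $A$ that contain $y$ and are finite in the sense of $\Omega$.
\end{defi}

This is the coarse pseudofinite dimension of \cite{Hrushovski}. Given real numbers $\tau_1\geq\cdots\geq\tau_d$, we call $w$ a \emph{break} if $w=d$ or $\tau_w>\tau_{w+1}$.

\begin{prop}\label{count}
Let $y\in E^s$ be a vector of integers whose locus over $F_\emptyset$ has dimension $d$. Let $g\in E$ be a nonzero integer, and let $\epsilon>0$. Then there are real numbers $\tau_1\geq\cdots\geq\tau_d\geq0$ with
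\[\delta(y)\leq\tau_1+\cdots+\tau_d+\epsilon,\]
and for each break $w$ there is a subfield $F\subseteq E$ over which the locus $W$ of $y$ has dimension $w$, such that the following holds.

Let $f_1,\ldots,f_R$ be polynomials over $\zz$ whose values at $y$ are linearly independent over $F$. Let $Q$ be an integer that divides these values and divides a standard power of $g$. Then there is a set $\Gamma\subset\nn^w$ of size $R$ with
\begin{equation}\label{key}
\sum_{a\in\Gamma}(\tau_1a_1+\cdots+\tau_wa_w)\leq\sum_{l=1}^R\log_X|f_l(y)/Q|.
\end{equation}
If no nontrivial $E$-linear combination of the $f_l$ vanishes on $W$ to order greater than $T$ at $y$, then moreover $\sum_{a\in\Gamma}|a|\leq RT$.
\end{prop}

\begin{proof}
\emph{Step 1: the flag of subvarieties.}
Choose a positive $\eta\in\qq$ with $d^2\eta\leq\epsilon$, and $J\in\nn$ with $X^{\eta J}>2\max_k|y_k|$. Let $\mathcal P$ consist of the $k$th prime after $X^\eta$, for all standard $k\geq 1$. Each $p\in\mathcal P$ is definable and has $\log_Xp=\eta$. Consequently, an element of $E^\times$ is a unit at all but finitely many primes of $\mathcal P$.

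For finite $P\subset\mathcal P$, let $G_P$ be the group of automorphisms of $\Omega$ fixing the least nonnegative residues of $y$ modulo the primes of $P$. Let $F_P$ be its fixed field in $E$. By saturation and homogeneity, $F_P$ consists of the elements of $E$ definable from these residues. It is algebraically closed in $E$, because an order-preserving permutation of a finite set is trivial. So the locus $W_P$ of $y$ over $F_P$ is geometrically irreducible. We regard $W_P$ as a variety over $E$. It is smooth at $y$, and it shrinks as $P$ grows.

By Ramsey's theorem, after passing to an infinite subset of $\mathcal P$ we may assume that $\dim W_P=d_{\#P}$ depends only on $\#P$, whenever $\#P\leq J$. Thus $d=d_0\geq\cdots\geq d_J=0$. Call $i\geq1$ \emph{stable} if $i=d$ or if $i$ occurs at least twice in this sequence. If $P\subset P'$ and the two loci have equal dimension, they coincide. For stable $i$, any two sets $P$ with $\dim W_P=i$ are connected by a chain of such inclusions, taken in either direction. So all these $W_P$ are one variety $W^i$, which does not depend on the primes.

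For each stable $i$, choose $s-i$ equations of $W^i$ having a nonzero Jacobian minor at $y$, and let $z$ denote the $i$ coordinates not used in the minor. Discard the finitely many primes at which the coefficients of these equations are not integral or the minor is not a unit. A polynomial $f$ over $\zz$ has a Taylor expansion $\sum_cf^{[c]}(z-z(y))^c$ on $W^i$. By Hensel's lemma, for each remaining prime $p$ the coefficients $f^{[c]}$ are $p$-integral, and
\begin{equation}\label{taylor}
f(y')\equiv\sum_{|c|<M}f^{[c]}\big(z(y')-z(y)\big)^c\pmod{p^M}
\end{equation}
for every $M\in\nn$ and every integral point $y'\in W^i$ with $y'\equiv y\pmod p$.

\emph{Step 2: the count.}
We choose distinct $p_1,\ldots,p_J\in\mathcal P$ in succession, writing $P_j=\{p_1,\ldots,p_j\}$. By Noether normalization, there are $d_j$ linear forms over $\zz$ such that each coordinate of $y$ satisfies a monic equation over the $F_{P_j}$-algebra generated by their values at $y$. Choose $p_{j+1}$ so that the elements of $F_{P_j}$ occurring in these equations are $p_{j+1}$-integral. Then the residue of $y$ modulo $p_{j+1}$ lies in a set of size $O(p_{j+1}^{d_j})$ that is definable from the earlier residues. The $J$ residues determine $y$, so
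\[\delta(y)\leq\eta(d_0+\cdots+d_{J-1}).\]

For $1\leq i\leq d$, let $J_i$ be the largest $j$ such that $d_j$ is stable and at least $i$. Put $\tau_i=\eta J_i$. At most $J_i+d$ of the $d_j$ are at least $i$, so $\delta(y)\leq\sum\tau_i+d^2\eta$. The breaks are exactly the stable numbers. Let $F_i$ and $G_i$ be the field and the group attached to $P_{J_i}$. The locus of $y$ over $F_i$ has dimension at least $i$, and it is $W^i$ when $i$ is stable. For a break $w$, we take $F=F_w$.

\emph{Step 3: the derivations.}
Choose a transcendence basis of $E$ that contains a transcendence basis of each $F_i$. The derivations $\partial/\partial u$, for $u$ in this basis, commute. Those with $u\notin F_i$ kill $F_i$, and the corresponding vectors $\partial y/\partial u$ span the tangent space at $y$ of its locus over $F_i$. We can therefore select $\partial_1,\ldots,\partial_w$ among them, one at a time, so that $\partial_i$ kills $F_i$ and $\partial_1y,\ldots,\partial_wy$ are linearly independent.

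Put $f=(f_1,\ldots,f_R)$ and $v=f(y)$. If $i\leq w$ is stable, then $\exp(t_1\partial_1+\cdots+t_i\partial_i)y$ is a formal parametrization of $W^i$ at $y$. In it, $f$ has the expansion $\sum_c t^c\,\partial^cv/c!$. Comparing with the coordinates $z$, we find for every $M$ that
\begin{equation}\label{spans}
\operatorname{span}_E\{\partial^cv:c\in\nn^i,\ |c|\leq M\}=\operatorname{span}_E\{f^{[c]}:c\in\nn^i,\ |c|\leq M\}.
\end{equation}
As functions on $W=W^w$, the $f_l$ are independent over $F$, and hence over $E$. Since $W$ is geometrically irreducible, the span \eqref{spans} with $i=w$ is all of $E^R$ for large $M$.

Let $\Gamma$ be given by Lemma~\ref{staircase}. Under the last hypothesis of the proposition, the span is already $E^R$ for $M=T$. Some $w$-free set then has $\mu_w\leq RT$, and so $\mu_w(\Gamma)\leq RT$.

\emph{Step 4: the determinant.}
By Lemma~\ref{realize}, there is a $0$-family $(\sigma_a)$ of automorphisms of $\Omega$ such that
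\[\Delta=\det\big(\sigma_a(v)\big)_{a\in\Gamma}\neq0.\]
Let $p=p_j$ with $j\leq J_1$, and let $i\leq w$ be the largest index with $j\leq J_i$. Then $i$ is stable. We claim that $p^{\mu_i(\Gamma)}$ divides $\Delta$.

Write the elements of $\Gamma$ as $(a,b)$ with $a\in\nn^i$. The automorphisms $\sigma_b=\sigma_{(0,b)}$ form an $i$-family. Since $\sigma_b^{-1}\sigma_{(a,b)}$ fixes $F_i$, it sends $y$ to an integral point of $W^i$ that is congruent to $y$ modulo $p$. Use \eqref{taylor} at this point, with $M=\mu_i(\Gamma)$, and then apply $\sigma_b$. Modulo $p^M$, this writes the row $\sigma_{(a,b)}(v)$ as an integral combination of the vectors $p^{|c|}\sigma_b(f^{[c]})$.

Expand $\Delta$ by multilinearity, choosing one index $c$ for each row. If $\sum|c|\geq M$, the resulting term is divisible by $p^M$. If $\sum|c|<M$, then by \eqref{spans} the term is a combination of determinants with rows $\sigma_b(\partial^{c'}v)$, where $\sum|c'|<\mu_i(\Gamma)$ and there are $\#\Gamma_b$ rows for each $b$. Such a determinant vanishes, either because a row is repeated or by Lemma~\ref{staircase}. This proves the claim.

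We may assume that the primes dividing $g$ were also discarded in Step 1. Then no $p_j$ divides any $\sigma_a(Q)$, so the claim also holds for the nonzero integer $\det(\sigma_a(v/Q))$. The value of $\log_X|\cdot|$ on this integer is at most the right side of \eqref{key}. By the claim, it is at least
\[\tau_w\mu_w(\Gamma)+\sum_{i<w}(\tau_i-\tau_{i+1})\mu_i(\Gamma),\]
which is the left side of \eqref{key}.
\end{proof}

\section{From Number Fields to Integral Points}\label{sec:fields}

Fix $G$ and $\theta>0$, and suppose that the bound $N(n,G,X)\ll X^{\theta+\epsilon}$ fails for some $\epsilon$. Then there are a rational $\theta'>\theta$ and arbitrarily large integers $X$ for which at least $X^{\theta'}$ of our fields have $X/2<|D_K|\leq X$. Take the infinite integer $X\in\Omega$ to have this property, and code isomorphism classes of fields by integers. By saturation, one of these fields $K$ lies in no definable set $A$ with $\log_X\#A<\theta'$. Then $\delta(y)\geq\theta'$ for every $y$ from which $K$ is definable.

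To prove the bound, it therefore suffices to do the following: \emph{given $K$ with $X/2<|D_K|\leq X$ and $\epsilon>0$, find a vector $y$ from which $K$ is definable and for which $\delta(y)\leq\theta+\epsilon$.} Here $K$ is a degree $n$ extension of $\Omega$ with Galois group $G$. First-order facts about number fields apply to it by transfer. For $\beta\in K$ we write $\beta^{(1)},\ldots,\beta^{(n)}$ for the conjugates and $\|\beta\|=\max_j|\beta^{(j)}|$.

Our vectors $y$ will arise as follows. Take $\alpha_1,\ldots,\alpha_r\in\oo_K$ such that $\alpha_1$ generates $K$, and suppose that
\[\log_X\|\alpha_a\|\leq h_a,\qquad 0<h_1\leq\cdots\leq h_r.\]
The points $x_j=(\alpha_1^{(j)},\ldots,\alpha_r^{(j)})\in\af^r$ are distinct. Let $x=(x_1,\ldots,x_n)$, and let $y$ list the values at $x$ of a finite set of generators for the ring of $G$-invariant polynomials over $\zz$ on $(\af^r)^n$. Then $y$ is a vector of integers of $E$. It determines the orbit of $x$, and hence $K$.

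\begin{defi}
Let $\beta_1,\ldots,\beta_m\in\oo_K$. We call elements $\sum_lc_{al}\beta_l$, indexed by $a$, \emph{general combinations} of the $\beta_l$ if the $c_{al}$ are integers between $1$ and $\log X$ that are algebraically independent over the field generated by $F_\emptyset$ and all the $\beta_l^{(j)}$.
\end{defi}

General combinations exist, since that field is countable while $\Omega$ has uncountably many integers between $1$ and $\log X$. Note that $\log_Xc_{al}=0$.

Let $O_j$ be the orbit of $x_j$ under the subgroup of $G$ fixing $1,\ldots,j-1$, and put $n_j=\#O_j$. Thus $\prod_jn_j=\#G$. For a closed set $Z\subset\af^r$ of pure dimension $\rho<r$, put $c(Z)=h_r^\rho/\deg Z$, and put $c(\af^r)=h_1\cdots h_r$.

\begin{lm}\label{majorize}
For $1\leq j\leq n$, let $\lambda_{j1},\ldots,\lambda_{jr}$ be positive numbers such that
\[n_j\,c(Z)\leq\lambda_{j1}\cdots\lambda_{j\rho}\]
whenever $Z\supseteq O_j$ has pure dimension $\rho\geq1$. Then the numbers $\tau_i$ attached to $y$ by Proposition~\ref{count} satisfy
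\[\tau_1\leq\max_{j,a}\lambda_{ja}\qquad\text{and}\qquad\sum_i\tau_i\leq\sum_{j,a}\lambda_{ja}.\]
If all the $\alpha_a$ have trace zero, the index $j=n$ may be omitted throughout.
\end{lm}

\begin{proof}
Let $w$ be a break with $\tau_w>0$, and let $F$ be its field. The locus $Z_j$ of $x_j$ over $F(x_1,\ldots,x_{j-1})$ contains $O_j$, and the dimensions $\rho_j$ of the $Z_j$ add up to $w$. We first show that
\begin{equation}\label{product}
\tau_1\cdots\tau_w\leq\Lambda,\qquad\text{where }\Lambda=\prod_{j=1}^nn_j\,c(Z_j).
\end{equation}

For each $j$, choose $\rho_j$ linear forms over $\zz$ that give a map $Z_j\to\af^{\rho_j}$ of degree $\deg Z_j$. When $\rho_j=r$, use the coordinates. The values $\ell_1,\ldots,\ell_w$ of all these forms are a transcendence basis of $F(x)/F$, and $[F(x):F(\ell)]=\prod_j\deg Z_j$. Multiply a fixed basis of $F(x)/F(\ell)$, consisting of monomials in $x$, by monomials in $\ell$. As $k\to\infty$, this produces at least
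\[(1+o(1))\frac{k^w}{w!\prod_jc(Z_j)}\]
elements of $\zz[x]$ that are independent over $F$ and whose conjugates all have $\log_X|\cdot|\leq k$.

The extension $F(x)/F(y)$ is Galois with group $G$. If $\gamma$ runs over a fixed monomial basis of it, the map $u\mapsto(\tr(u\gamma))_\gamma$ is injective. So the traces of our elements times the $\gamma$ span an $F$-space of dimension at least $(1+o(1))k^w/(w!\Lambda)$. They lie in $\zz[y]$ and have $\log_X|\cdot|\leq k+O(1)$. Hence there are polynomials $f_1,f_2,\ldots$ over $\zz$, with values independent over $F$, such that
\[\log_X|f_l(y)|\leq(1+o(1))(w!\,\Lambda\, l)^{1/w}\qquad(l\to\infty).\]
On the other hand, the $l$th smallest value of $\tau_1a_1+\cdots+\tau_wa_w$ on $\nn^w$, counted with multiplicity, is $(1+o(1))(w!\,\tau_1\cdots\tau_w\,l)^{1/w}$. Taking $Q=1$ and $R\to\infty$ in \eqref{key} gives \eqref{product}.

If $\rho_j=0$, then $n_jc(Z_j)\leq1$. This is the case for $j=n$ when the traces vanish. List the $\lambda_{ja}$ in decreasing order as $\lambda_1,\lambda_2,\ldots$. By \eqref{product},
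\[\sum_{i\leq w}\log\tau_i\leq\sum_{i\leq w}\log\lambda_i\]
at $w=0$ and at each break with $\tau_w>0$. The left side is linear between breaks and the right side is concave, so the inequality holds for every $w$ with $\tau_w>0$. The case $w=1$ is the first assertion. The second follows because weak majorization is preserved by the increasing convex function $\exp$.
\end{proof}

We will bound degrees by a specialization that is standard in the study of Seshadri constants. Call a collection of points \emph{generic} if all their coordinates are algebraically independent over $\qq$.

\begin{lm}\label{grid}
Let $b$ be a positive integer. If a closed set $Z\subseteq\af^r$ of pure dimension $\rho$ contains $M\leq b^r$ generic points, then $\deg Z\geq M/b^\rho$.
\end{lm}

\begin{proof}
The $M$-tuples in $\pp^r$ lying on an effective cycle of dimension $\rho$ and degree $\deg Z$ form a closed set defined over $\qq$, because the Chow variety is proper. This set contains a generic tuple, so it contains every tuple. In particular, some such cycle passes through $M$ points of the grid $\{1,\ldots,b\}^r$. The grid is the base locus of a linear system of forms of degree $b$, and $\rho$ general members of that system cut the cycle in a finite set. By B\'ezout's theorem, $M\leq b^\rho\deg Z$.
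\end{proof}

\section{Proof of Theorem~\ref{mainthm}}\label{sec:large}

The lattice $\oo_K$ may be far from round, so we will take the $\alpha_a$ in a suitable ideal. The following argument is of the kind used to rule out escape of mass for torus orbits; compare \cite{ELMV}.

\begin{lm}\label{ideal}
Let $0<\epsilon<\frac12$, and let $K$ be a number field of degree $n$ with $D=|D_K|$ large in terms of $n$ and $\epsilon$. Then some ideal $\ida\subset\oo_K$ with $D\leq\nm\ida\leq2D$ contains $n$ linearly independent elements $\beta$ with $\|\beta\|\leq D^{\frac3{2n}+\epsilon}$.
\end{lm}

\begin{proof}
Count the ideals with norm in $[D,2D]$ using a smooth weight, and move the contour to the critical line. By the Brauer--Siegel theorem, the residue contributes $D^{1+o(1)}$. By the convexity bound for $\zeta_K$, the integral contributes at most $D^{3/4+o(1)}$. So there are at least $D^{1-o(1)}$ such ideals.

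Put $Y=D^{(3/2-\epsilon)/n}$. The successive minima of $\oo_K$ are all $\ll D^{1/n}$ by \cite[Theorem 3.1]{BSTTTZ}. Hence there are $\ll Y^n/\sqrt D=D^{1-\epsilon}$ elements $\beta\in\oo_K$ with $0<\|\beta\|\leq Y$. Each lies in $D^{o(1)}$ ideals, so one of our ideals $\ida$ contains none of them. By Minkowski's second theorem, the last minimum of $\ida$ is $\ll D^{3/2}/Y^{n-1}=D^{\frac3{2n}+\frac{n-1}{n}\epsilon}$.
\end{proof}

Let $\xi_1,\ldots,\xi_n$ be blocks of $r$ variables each. Let $V(k,m)$ be the space of polynomials over $\qq$ that are homogeneous of degree $k$ in each block and vanish to order at least $m$ along each diagonal $\xi_i=\xi_j$.

\begin{lm}\label{divisible}
Let $m$ be even, and let $\Phi\in V(k,m)$ have coefficients in $\zz$. Let $D'$ be the largest divisor of $|D_K|$ prime to $n!$. If all the $\alpha_a$ lie in an ideal $\ida$, then $\Phi(x)$ is divisible by $(\nm\ida)^k(D')^{m/2}$.
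\end{lm}

\begin{proof}
Localize at a rational prime $p$. Then $\ida$ has a generator $\gamma$, and $\Phi(x)=(\nm\gamma)^k\Phi(x')$, where $x'$ is formed from the $p$-integral elements $\alpha_a/\gamma$. This suffices when $p\leq n$.

When $p>n$, the prime $p$ is not a common index divisor, so the localized ring of integers is $\zz_{(p)}[\zeta]$ for some $\zeta$. Thus $x'_j=P(\zeta^{(j)})$, where $P$ is a vector of polynomials over $\zz_{(p)}$. By Gauss's lemma, $\Phi(P(T_1),\ldots,P(T_n))$ is divisible by $\prod_{i<j}(T_i-T_j)^m$ over $\zz_{(p)}$. So $\Phi(x')$ is divisible by $\disc(\zeta)^{m/2}$, which is $D_K^{m/2}$ times a unit.
\end{proof}

The next proof is that of the local lemma of \cite{AKS}, specialized to our subspaces.

\begin{lm}\label{local}
Let $r\geq2$, and define $t\in(0,1)$ by $(t(2-t))^{r-1}=\frac1{10n}$. If $k$ is large and $m=2\lfloor tk/2\rfloor$, then
\[\dim V(k,m)\geq2^{-n}\binom{k+r-1}{r-1}^n.\]
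\end{lm}

\begin{proof}
First consider a form $\Phi$ of bidegree $(k,k)$ in two blocks. Write $\Phi(\xi,\xi+u)=\sum_j\Phi_j(\xi,u)$, where $\Phi_j$ has bidegree $(2k-j,j)$. Euler's identity in the second block gives $(\xi\cdot\nabla_u)\Phi_{j+1}=(k-j)\Phi_j$. So $\Phi$ vanishes to order $m$ on the diagonal as soon as $\Phi_{m-1}=0$. The number of conditions, divided by the dimension of the space of all $\Phi$, is at most
\[\binom{2k-m+r}{r-1}\binom{m+r-2}{r-1}\binom{k+r-1}{r-1}^{-2}.\]
This tends to $(t(2-t))^{r-1}$, so it is below $\frac1{8n}$ for large $k$.

For a set $S$ of pairs $\{i,j\}$, let $V_S$ be defined like $V(k,m)$, but with vanishing imposed only for the pairs in $S$. We show by induction on $\#S$ that, for every pair $\pi\notin S$,
\begin{equation}\label{lll}
\dim V_{S\cup\{\pi\}}\geq\left(1-\frac1{4n}\right)\dim V_S.
\end{equation}
Let $S'$ consist of the pairs in $S$ disjoint from $\pi$. Fewer than $2n$ pairs have been removed, so the inductive hypothesis gives
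\[\dim V_S\geq\left(1-\frac1{4n}\right)^{2n}\dim V_{S'}\geq\frac12\dim V_{S'}.\]
The space $V_{S'}$ is the tensor product of the full space of forms in the two blocks of $\pi$ with a space of forms in the other blocks. Hence $\pi$ imposes at most $\frac1{8n}\dim V_{S'}\leq\frac1{4n}\dim V_S$ conditions on $V_{S'}$, and no more on its subspace $V_S$. This proves \eqref{lll}. Applying \eqref{lll} to each of the $\binom n2$ pairs gives the lemma.
\end{proof}

\begin{lm}\label{width}
Let $x_1,\ldots,x_n\in\af^r$ be generic, with $n\geq2^r$. Let $f$ be a nonzero polynomial, over any field containing their coordinates, that is symmetric in the $n$ blocks and has degree at most $k'$ in each. Then $f$ vanishes at $x$ to order at most $k'(n+2^r)/2$.
\end{lm}

\begin{proof}
The multiplicities of a nonzero polynomial of degree at most $k'$ at the points of $\{0,1\}^r$ add up to at most $2^{r-1}k'$, by the Schwartz--Zippel lemma with multiplicities \cite{DKSS}. So no such polynomial has multiplicity greater than $k'/2$ at all these points. This says that a certain matrix has full rank, so the same is true for any $2^r$ generic points.

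Regard $f$ as a polynomial in $\xi_2,\ldots,\xi_n$, and apply this to one of its nonzero coefficients. We find a derivative in $\xi_1$ of order at most $k'/2$, and a point $x_j$, such that differentiating and substituting $\xi_1=x_j$ leaves a nonzero polynomial. Repeat with the following blocks, always taking an unused point, for as long as $2^r$ points remain unused. For each of the last $2^r-1$ blocks, take any unused point and a suitable derivative of order at most $k'$. Thus some derivative of $f$ of order at most $k'(n+2^r)/2$ is nonzero at a permutation of $x$. Since $f$ is symmetric, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
By Schmidt's bound, we may assume that $n$ is large. It suffices to treat each transitive group $G$ separately, with $K$ as in Section~\ref{sec:fields}. In this proof, the constants implied by $O(\cdot)$ are absolute.

Let $r$ be the largest integer with $r2^r\leq n$. Then $r=\log_2n+O(\log\log n)$ and $n\leq3^r$. The number $t$ of Lemma~\ref{local} satisfies
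\begin{equation}\label{tvalue}
1-t=\sqrt{1-(10n)^{-1/(r-1)}}=\frac1{\sqrt2}+O\left(\frac{\log r}{r}\right).
\end{equation}
Apply Lemma~\ref{ideal} with $\epsilon=\frac1{rn}$, and let $\alpha_1,\ldots,\alpha_r\in\ida$ be general combinations of the $n$ elements it provides. We may take every $h_a$ equal to $h=\frac3{2n}+\frac1{rn}$. The coordinates of $x$ are algebraically independent over $F_\emptyset$, so $d=rn$.

Apply Proposition~\ref{count} with $g=D'\nm\ida$ and $\epsilon=1$. By Lemma~\ref{grid}, the hypothesis of Lemma~\ref{majorize} holds with every $\lambda_{ja}=3h$. Hence
\begin{equation}\label{crude}
\tau_1\leq3h\leq5/n.
\end{equation}

We now choose polynomials for the break $w=d$. Let $k\in\nn$ be large in terms of $n$, and let $m$ be as in Lemma~\ref{local}. Multiply a basis of $V(k,m)$ with coefficients in $\zz$ by the monomials $\prod_j\xi_{j1}^{c_j}$ with $0\leq c_j\leq k/r$. Different monomials give different multidegrees, so we obtain at least $2^{-n}(k^r/r!)^n$ independent polynomials $\Psi$.

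The $n!$ monomials $\gamma=\prod_j\xi_{j1}^{c_j}$ with $0\leq c_j<j$ form a basis of $\qq(\xi)$ over $\qq(\xi)^{S_n}$. So the map $\Psi\mapsto\big(\sum_{\sigma\in S_n}\sigma(\Psi\gamma)\big)_\gamma$ is injective. Among these sums we can therefore find independent symmetric polynomials $f_1,\ldots,f_R$ over $\zz$, with
\begin{equation}\label{rank}
R\geq\frac{(k^r/r!)^n}{2^n\,n!}\geq\left(\frac{k^r}{2n\cdot r!}\right)^n.
\end{equation}
They have degree at most $k'=k+k/r+n$ in each block. Being invariant under $G$, they may be regarded as polynomials in $y$. Their values are independent over the field $F$ of the break $d$, because the coordinates of $x$ are algebraically independent over $F$.

The space $V(k,m)$ is stable under $S_n$. By Lemma~\ref{divisible}, all the values are thus divisible by $Q=(\nm\ida)^k(D')^{m/2}$, and
\[\log_X|f_l(x)/Q|\leq hnk'-k-\frac m2=k\left(\frac{1-t}{2}+O\left(\frac1r\right)\right).\]
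The locus $W$ is $(\af^r)^n/G$, and the quotient map is \'etale at $x$. So by Lemma~\ref{width} we may take $T=k'(n+2^r)/2=\frac{nk}2(1+O(1/r))$.

Let $\Gamma\subset\nn^d$ be given by Proposition~\ref{count}. Let $\bar a_i$ be the average of $a_i$ over $\Gamma$, and put $u_i=2r(\bar a_i+1)/k$. Since $k$ is large, the two conclusions of the proposition give
\begin{equation}\label{linear}
\sum_{i=1}^d\tau_iu_i\leq r(1-t)+O(1)\qquad\text{and}\qquad\frac1d\sum_{i=1}^du_i\leq1+O\left(\frac1r\right).
\end{equation}

It remains to see that most $u_i$ are close to $1$. A random element of $\nn$ with mean $\mu$ has entropy at most $1+\log(\mu+1)$. By subadditivity of entropy for the uniform distribution on $\Gamma$,
\[\log R\leq\sum_{i=1}^d\big(1+\log(\bar a_i+1)\big).\]
By \eqref{rank} and Stirling's formula, $\frac1d\log R\geq1+\log\frac k{2r}-O(\frac{\log r}r)$. Therefore $\frac1d\sum_i\log u_i\geq-O(\frac{\log r}r)$. Combining this with \eqref{linear} gives
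\[\frac1d\sum_{i=1}^d(u_i-1-\log u_i)=O\left(\frac{\log r}r\right).\]
Now $u-1-\log u\geq\frac12\max(1-u,0)^2$ for all $u>0$. By the Cauchy--Schwarz inequality, $\sum_i\max(1-u_i,0)=O(n\sqrt{r\log r})$. Using \eqref{tvalue}, \eqref{crude} and \eqref{linear}, we conclude that
\[\delta(y)\leq1+\sum_i\tau_iu_i+\tau_1\sum_i\max(1-u_i,0)\leq\frac r{\sqrt2}+O\big(\sqrt{r\log r}\big).\]
Since $r\leq\log_2n$, the theorem follows from the reduction in Section~\ref{sec:fields}.
\end{proof}

\section{Proof of Theorem~\ref{explicit} in Cases (a) and (b)}\label{sec:explicit}

In this section $G=A_n$, and $K$ is as in Section~\ref{sec:fields}. The orbit sizes $n_1,\ldots,n_{n-1}$ are $n,n-1,\ldots,3,1$. Let $\beta_1,\ldots,\beta_{n-1}$ realize the successive minima of the lattice of trace zero elements of $\oo_K$, and put $\nu_l=\log_X\|\beta_l\|$. Each $\beta_l$ generates $K$, since $A_n$ is primitive, and so $|\disc(\beta_l)|\geq|D_K|$. Together with Minkowski's second theorem, this gives
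\begin{equation}\label{minima}
0<\nu_1\leq\cdots\leq\nu_{n-1},\qquad\nu_1+\cdots+\nu_{n-1}=\tfrac12.
\end{equation}
The high transitivity of $A_n$ lets us avoid the largest minima.

\begin{lm}\label{position}
Let $m\leq n-1$. Any $m+1$ of the $n$ vectors $(1,\beta_1^{(j)},\ldots,\beta_m^{(j)})$ are linearly independent.
\end{lm}

\begin{proof}
Some $m+1$ of them are independent, because $1,\beta_1,\ldots,\beta_m$ are independent in $K$. The Galois group $A_n$ is transitive on the subsets of size $m+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{explicit}(a)]
Put $m=\binom{q+1}2-1$ and $s=n+1-2m$. The definition of $q$ gives $q\geq3$ and $0\leq s\leq2q+1$. Take $r=2$ and $\alpha_1=\beta_1$, and let $\alpha_2$ be a general combination of $\beta_1,\ldots,\beta_m$. With $h_1=\nu_1$ and $h_2=\nu_m$, \eqref{minima} gives
\begin{equation}\label{heights}
(n-1)h_1+(n-m)(h_2-h_1)\leq\tfrac12.
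\end{equation}

We claim that, for $u\leq q$, no $\binom{u+1}2$ of the points $x_j$ lie on a curve of degree less than $u$. Lying on such a curve is the vanishing of a determinant. Keep the first coordinates of the points fixed; they are distinct. As a polynomial in the second coordinates, the determinant is invariant under a common translation. It is not identically zero, as one sees by placing $u$ points on a horizontal line, $u-1$ on another, and so on. By Lemma~\ref{position}, it is therefore a nonzero polynomial in the coefficients of the combination $\alpha_2$. This proves the claim.

For $j\geq1$, let $u(j)$ be the largest $u\leq q$ with $u(u-1)\leq j$. If $j\neq2$, then $\binom{u(j)+1}2\leq j$, so a curve through $j$ of our points has degree at least $u(j)$. In Lemma~\ref{majorize}, we may thus assign the numbers $jh_2/u(j)$ and $u(j)h_1$ to the orbit of size $j$. This gives
\[\delta(y)\leq Ah_2+Bh_1+\epsilon,\qquad A=\sum_j\frac j{u(j)},\quad B=\sum_ju(j),\]
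where $j$ runs over $\{1,3,4,\ldots,n\}$.

Consider $A-B=\sum_j(j-u(j)^2)/u(j)$. The terms with $j\leq5$ add up to zero. For $3\leq u\leq q$, the terms in any initial segment of $u(u-1)\leq j<u(u+1)$ have a nonpositive sum. At most $s$ terms remain, and each is at most $3$. Hence $A-B\leq3s$. Since $B\geq2n-3\geq3(m-1)$, we get $(A-B)(m-1)\leq Bs$. This rearranges to $\frac A{n-m}\leq\frac{A+B}{n-1}$. By \eqref{heights},
\[Ah_2+Bh_1=(A+B)h_1+A(h_2-h_1)\leq\frac{A+B}{2(n-1)}.\]

Finally, a telescoping sum shows that
\[\frac j{u(j)}+u(j)=\frac jq+q-\sum_{l=2}^q\max\left(1-\frac j{l(l-1)},\,0\right).\]
Sum this over $1\leq j\leq n$, and remove the term $j=2$, which equals $3$. We obtain
\[A+B=\frac{n(n+1)}{2q}+nq-\sum_{l=2}^q\frac{l(l-1)-1}2-3=\frac{n(n+1)}{2q}+nq-\frac{q^3-4q+21}6.\]
This is the stated exponent. Its asymptotic form follows from $q=\sqrt n+O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{explicit}(b)]
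Put $M=2^r$, and let $\alpha_1,\ldots,\alpha_r$ be general combinations of $\beta_1,\ldots,\beta_{M-1}$. By \eqref{minima}, we may take every $h_a$ equal to $h=\frac1{2(n+1-M)}$. By Lemma~\ref{position}, any $M$ of the points $x_j$ become generic after translation by a vector of new indeterminates. So Lemma~\ref{grid} shows that a closed set of pure dimension $\rho$ containing $O_j$ has degree at least $\min(n_j,M)/2^\rho$.

We may therefore apply Lemma~\ref{majorize} with $\lambda_{j1}=2h\max(1,n_j/M)$ and $\lambda_{ja}=2h$ for $a\geq2$. This gives
\[\delta(y)\leq2h\left((n-1)r+\frac{(n-M)(n+1-M)}{2M}\right)+\epsilon=\theta+\epsilon.\]
If $n\geq8$, choose $r$ so that $u=n/M$ lies in $[4,8)$. On this interval $\frac{u-1}2<\frac43\log_2u$, by concavity. Hence $\theta\leq\frac43r+\frac{u-1}2<\frac43\log_2n$.
\end{proof}

\section{Proof of Theorem~\ref{explicit} in Case (c)}

In the lowest degrees a single generator does better, and we no longer need $\Omega$. We combine Bhargava's sieve \cite{Bhargava} with the fibration by curves of Larson and Rolen \cite{LR}.

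We use the Bombieri--Pila bound for boxes with unequal sides, in the form stated in \cite[\S2]{CD}. Let $P\in\zz[u,z]$ be irreducible over $\qq$ and of bounded degree. Let $T$ be the largest value of $B_1^iB_2^j$ over the monomials $u^iz^j$ occurring in $P$. Then the number of integral zeros of $P$ with $|u|\leq B_1$ and $|z|\leq B_2$ is
\begin{equation}\label{lopsided}
\ll T^\epsilon\exp\left(\frac{\log B_1\log B_2}{\log T}\right).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{explicit}(c)]
It suffices to count the fields with $X/2<D_K\leq X$. Put $H=X^{1/(2n-2)}$. By Minkowski's theorem, each of them is defined by a polynomial
\[f=t^n+a_2t^{n-2}+\cdots+a_n\in\zz[t],\qquad|a_j|\ll H^j.\]
Since $D_K$ is a square, it takes at most $X^{1/2}$ values. Fix one of them.

Let $p>n$ be a prime with $v_p(D_K)=k>0$. Ramification at $p$ is tame, so $2\leq k\leq n-1$, and $f$ has at most $n-k$ distinct roots in $\overline{\mathbb F}_p$. Write $f=\prod_{i=1}^{n-k}(t-z_i)^{e_i}$ over $\overline{\mathbb F}_p$, with all $e_i\geq1$. The coefficients $a_2,\ldots,a_{n-k}$ determine the sums $\sum_ie_iz_i^j$ for $1\leq j\leq n-k$. Since $p>n$, Vandermonde's determinant shows that these $n-k$ forms have no common nontrivial zero. So they take any given values at most $(n-k)!$ times. Thus $a_2,\ldots,a_{n-k}$ leave only $O(1)$ possibilities for $f$ modulo $p$.

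Let $m_j$ be the product of the primes $p>n$ with $v_p(D_K)\geq n-j+1$. Once $a_2,\ldots,a_{j-1}$ are chosen, $a_j$ lies in $\ll X^\epsilon$ classes modulo $m_j$. We have $m_2\cdots m_n\gg X$ and $m_n\leq X^{1/2}=H^{n-1}$. For $2\leq j\leq n-1$ we also have $m_j\leq X^{1/(n-j+1)}\leq H^j$, so there are $\ll X^\epsilon H^j/m_j$ choices for $a_j$.

Fix $a_2,\ldots,a_{n-1}$ and a class modulo $m_n$. Write $a_n=a+m_nu$ with $0\leq a<m_n$, so that $|u|\ll U=H^n/m_n$. Note that $U\geq H$. The discriminant of $f$ is a square, say $z^2$. If the polynomial $z^2-\disc(f)$ in $u$ and $z$ is irreducible over $\qq$, then \eqref{lopsided} leaves
\[\ll X^\epsilon U^{1/2}\leq X^\epsilon UH^{-1/2}\]
values of $u$. After renaming $\epsilon$, these fibers contribute in total
\[\ll X^{\frac12+\epsilon}\,H^{-\frac12}\prod_{j=2}^n\frac{H^j}{m_j}\ll X^{\frac n4-\frac1{4(n-1)}+\epsilon}.\]

As a polynomial in $a_n$, the discriminant has leading term $\pm n^na_n^{n-1}$. For $n=6$, $7$ and $8$ this is not a square in $\qq[a_n]$, so every fiber is irreducible. For odd $n$, Larson and Rolen \cite[\S4]{LR} show that the geometrically reducible fibers contain $\ll X^{\frac{(3n+1)(n+1)}{16(n-1)}}$ of our polynomials. When $n=9$, this exponent is $\frac{35}{16}$, which is smaller than $\frac94-\frac1{32}$.
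\end{proof}

\end{document}
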